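# Odd link homology for osp(1|2n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an odd link homology for every $\mathfrak{osp}(1|2n)$ and every colouring by dominant weights, with 2-adic coefficients. It categorifies the quantum $\mathfrak{so}(2n+1)$ invariant. For every $n$ it agrees with Webster's homology modulo 2 and differs from it in characteristic zero. For $\mathfrak{osp}(1|2)$ and the fundamental colour, it is odd Khovanov homology.

## 1. Introduction

Odd Khovanov homology [ORS] agrees with Khovanov homology modulo 2 but not rationally. Two questions have guided its study in representation theory.

1. Does it arise from categorified $\mathfrak{osp}(1|2)$, as Khovanov homology arises from categorified $\mathfrak{sl}_2$ in Webster's work [We1]? This was proposed in [HW, EL].
2. Is it the first of a family of odd homologies attached to $\mathfrak{osp}(1|2n)$? Mikhaylov and Witten [MW] predicted this from gauge theory.

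The best previous results are as follows.

- Quiver Hecke superalgebras [KKT] categorify half of the quantum supergroup and its simple modules [HW, KKO].
- Clark [Cl] constructed the decategorified invariants. He showed that for knots they are the $\mathfrak{so}(2n+1)$ invariants, up to a constant and a rescaling of $q$ by $\sqrt{-1}$. He left their categorification open.
- Vaz [V] constructed a link homology from a level-two superalgebra of type A. Schelstraete and Vaz [SV] proved that it is odd Khovanov homology.
- In rank one there are also extensions to tangles [NP] and to colours [Sp].

Both questions are recorded as open in [SV, §1]. We answer them affirmatively over the ring $\mathcal O$ of 2-adic integers. Put $\mathbb F=\mathcal O/2$.

**Theorem A.** *Let $n\ge1$, and let $\mathcal L$ be a framed oriented link coloured by dominant weights of $\mathfrak{so}(2n+1)$. The quiver Hecke superalgebras of $\mathfrak{osp}(1|2n)$ define a complex $C_n(\mathcal L)$ of graded free $\mathcal O$-modules whose homotopy type is an invariant of $\mathcal L$. Its reduction modulo 2 computes Webster's homology over $\mathbb F$. The graded Euler characteristic of its homology $H_n(\mathcal L)$ is the Reshetikhin–Turaev invariant, normalized as in [We1]. If all colours are the spin weight $\omega_n$, then $H_n(\mathcal L)$ is finitely generated.*

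**Theorem B.** *For $n=1$ and the colour $\omega_1$, we have $H_1(\mathcal L)\cong Kh_{\rm odd}(\mathcal L)\otimes\mathcal O$. The bigradings correspond under the reindexing that identifies Webster's $\mathfrak{sl}_2$ homology with Khovanov homology.*

**Theorem C.** *For every $n$, the theory $H_n\otimes\mathbb Q$ differs from Webster's. For the unknot coloured by $4\omega_n$, the homology two degrees below the top has rank 3, whereas Webster's has dimension 4 over every field.*

These coefficients retain the rational homology and all 2-primary torsion. We do not treat torsion of odd order or cobordism maps.

We use Webster's theorems in characteristic 2 as input. Our superalgebras are flat lifts of his algebras. Not every isomorphism of functors lifts along such a deformation, but we show that those needed for plat closures do. Theorem B rests on a rigidity theorem for the odd Khovanov cube (Proposition 8).

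**Conventions.** Modules are finitely generated graded right supermodules. A module over a category is a contravariant functor. A *shift* may change the homological degree, internal degree and parity. We write $\bar M=M\otimes^L_{\mathcal O}\mathbb F$.

We use the following standard forms of Nakayama's lemma, for bounded-above complexes with finitely generated homology over an algebra that is finite and free over $\mathcal O$.

**(N)** A map is a quasi-isomorphism if its reduction is. If $\bar M$ is concentrated in one degree, then $M$ is an $\mathcal O$-free module in that degree. If $\bar M$ is perfect, or projective, then so is $M$.

## 2. The superalgebras

Let $\alpha_1,\dots,\alpha_n$ be the simple roots of type $B_n$, with $\alpha_n$ short and $(\alpha_n,\alpha_n)=2$. Set $p(n)=1$ and $p(i)=0$ for $i<n$. Write $\mu^i=\langle\alpha_i^\vee,\mu\rangle$.

The quiver Hecke supercategory $R$ of [KKT] is the strict monoidal supercategory over $\mathcal O$ generated by objects $1,\dots,n$ and the following morphisms:

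- dots $x:i\to i$, of degree $(\alpha_i,\alpha_i)$ and parity $p(i)$;
- crossings $\tau:ij\to ji$, of degree $-(\alpha_i,\alpha_j)$ and parity $p(i)p(j)$.

On $ij$, with $\epsilon=(-1)^{p(i)p(j)}$, the relations are
$$\tau x_2-\epsilon x_1\tau=x_2\tau-\epsilon\tau x_1=\delta_{ij},\qquad
\tau^2=\begin{cases}0&i=j,\\ x_1^{1+p(i)}+x_2^{1+p(j)}&|i-j|=1,\\ 1&|i-j|>1.\end{cases}$$
On $iji$ with $|i-j|=1$, the difference $\tau_2\tau_1\tau_2-\tau_1\tau_2\tau_1$ is $1$ if $i<n$ and $x_3-x_1$ if $i=n$. It vanishes on all other triples. Reduced permutation diagrams times dot monomials form a basis [KKT].

Let $N(\mathbf i)$ count the pairs $r<s$ with $i_s=i_r+1$. Checking generators gives, for homogeneous $f:\mathbf i\to\mathbf j$,
$$|f|\equiv\tfrac12\deg f+N(\mathbf i)+N(\mathbf j)\pmod 2.\tag{1}$$
So parity is determined by degree. Recording it in an Euler characteristic amounts to Clark's rescaling of $q$.

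Let $R(\beta)$ be the algebra of morphisms between words of weight $\beta$. Its cyclotomic quotient $R^\Lambda(\beta)$ is defined by $x_1^{\Lambda^i}=0$ on words starting with $i$. Its dimension over $\mathbb Q_2$ equals that of the ordinary cyclotomic quiver Hecke algebra over any field ([KK, KKO]; closed formulas are in [HS]). Hence **$R^\Lambda(\beta)$ is $\mathcal O$-free**.

### Red strands

Following Webster, consider words in *black* letters $1,\dots,n$ and *red* letters, which are dominant weights. A *diagram* $X\to Y$ is a succession of dots on black strands and crossings of adjacent strands, in which two red strands cross at most once.

*Evaluate* a diagram in $R$ as follows. Insert $x^{\mu^i}$ whenever a black strand $i$ passes from the right to the left of a red strand $\mu$, and then erase the red strands.

Let $\tilde B_w(X,Y)\subset R$ be the span of the evaluations of diagrams with red permutation $w$. For $w=\mathrm{id}$ we obtain a monoidal supercategory $\tilde T$. A diagram is *violating* if one of its slices begins with a black letter. Let $T$ and $B_w$ be the quotients of $\tilde T$ and $\tilde B_w$ by the violating diagrams.

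Write $T^{\boldsymbol\lambda}$ for the part of $T$ with red sequence $\boldsymbol\lambda$, so $T^\emptyset=\mathcal O$. Put $P_X=T(-,X)$. Each $B_w$ is a $T$-bimodule. Set $B_k=B_{s_k}$ and $\sigma_k=-\otimes^L_TB_k$.

**Lemma 1.** *Fix $X,Y,w$. For each label-preserving matching of the black letters, choose a dotless diagram in which no two strands cross twice, and a height in it. Inserting dot monomials at these heights gives a basis of $\tilde B_w(X,Y)$. This basis remains independent in $\bar R$.*

*Proof.* The evaluation of such a diagram is $\pm$ a basis element of $R$, plus terms with shorter permutations. These leading terms are distinct, which gives both independence statements.

For spanning, use the usual induction on the number of crossings. It suffices that, up to sign and diagrams with fewer crossings, distant pieces commute, dots slide, bigons with a black side vanish, and triple-point moves hold. Only triple points involving a red strand need checking.

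With at most one black strand, the two evaluations are equal. With two black strands, we need
$$\tau x_1^ax_2^a=\pm x_1^ax_2^a\tau,\qquad \tau x_2^a=\pm x_1^a\tau+(\text{polynomial in }x_1,x_2)$$
for equal labels, and only dot slides for different labels. Both identities follow from the first relation of $R$. ∎

Webster's local relations hold for the evaluations modulo 2, and his spaces are spanned by the same diagrams. Thus $\bar T$ and $\bar B_w$ are his tensor product algebras and braiding bimodules over $\mathbb F$. The gradings agree after shifting each object and each $B_w$.

## 3. The even theory, and lifting the braiding

For a word $X$, let $M\mapsto M\cdot X$ be induction along $A\mapsto AX$, so that $P_A\cdot X=P_{AX}$. Its right adjoint is $(\mathrm{Res}_XN)(A)=N(AX)$. Both are functorial in $X\in\tilde T$. Call a word *sorted* if its red letters come first.

We use the following results of [We1, Chapters 4–8] over $\mathbb F$. Note that $w_0=-1$ in type $B_n$, so all colours are self-dual.

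**(E1)** The algebra $\bar T^{\boldsymbol\lambda}$ is finite-dimensional, and the functors $-\cdot X$ are exact. The functors $-\cdot i$ and $\mathrm{Res}_i$ form a categorical action. The rational ungraded Grothendieck group is $\bigotimes_rV_{\lambda_r}$. On it, $-\cdot i$, $\mathrm{Res}_i$ and $-\cdot\mu$ act as $F_i$, $E_i$ and $-\otimes v_\mu$. The form $\dim\mathrm{Hom}$ on projectives is the product of the contravariant forms.

**(E2)** On each side, $\bar B_w$ has a filtration by standard modules. These have finite projective dimension and embed in sums of the self-dual projectives $\bar P_Z$ with $Z$ sorted. In particular, every nonzero one-sided submodule of $\bar B_w$ is nonzero on some sorted word.

**(E3)** Stacking gives $\bar B_w\otimes^L\bar B_{w'}\cong\bar B_{ww'}$ when lengths add. Each $\bar\sigma_k$ is an equivalence, and it induces the flip of tensor factors on the ungraded Grothendieck group.

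**(E4)** There is a unique simple $\bar T^{(\mu,\mu)}$-module $\bar L_\mu$ of black weight $2\mu$ killed by all $\mathrm{Res}_i$, and it is self-dual. Coloured framed oriented tangles act by functors that depend only on the isotopy class. Changing framings or orientations gives a shift. Up to specified shifts:

- crossings act by $\bar\sigma_k^{\pm1}$;
- a cup at the far left acts by $\bar P_X\mapsto\bar L_\mu\cdot X$;
- a cap at the far left acts by derived tensor product with the reflected bimodule, which is left adjoint to the cup.

The homology of a link is finite-dimensional in each internal degree, and finite-dimensional overall for minuscule colours. Its Euler characteristic is the quantum invariant.

**Lemma 2.** *Each $T^{\boldsymbol\lambda}$ and each $B_w(X,Y)$ is $\mathcal O$-free of finite rank.*

*Proof.* Finite generation follows from (E1) and (E2) by Nakayama's lemma in each degree.

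Let $Z,Z'$ be sorted, and let $\Lambda$ be the sum of the red labels. Apply Lemma 1 to the part of a violating diagram $Z\to Z'$ before its violating slice. This writes it as a combination of diagrams that begin by moving one black strand to the far left. Their evaluations contain a factor $x_1^{\Lambda^i}$. So evaluation induces a map
$$B_w(Z,Z')\longrightarrow R^\Lambda(Z,Z').$$
It is an isomorphism: its inverse places a black diagram to the right of the red strands.

For general $X,Y$, consider
$$B_w(X,Y)\longrightarrow\bigoplus_{f,g}R^\Lambda,\qquad b\longmapsto(gbf)_{f,g}.\tag{2}$$
Here $f:Z\to X$ and $g:Y\to Z'$ run over finite spanning sets, with $Z,Z'$ sorted. By (E2), applied on both sides, this map is injective modulo 2. Its target is free, so its source has no torsion summand. ∎

**Lemma 3.** *The functors $-\cdot X$ are exact. The $\sigma_k$ are equivalences of bounded derived categories and satisfy the braid relations. When $\sigma_k$ acts on red strands of $M$, we have $\sigma_k(M\cdot X)\cong(\sigma_kM)\cdot X$, naturally in $M$ and $X$.*

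*Proof.* By Lemma 2, (E1) and (N), the module $A\mapsto T(Y,AX)$ is projective. This gives exactness.

Likewise, $B_k$ is perfect on each side, and both maps $T\to\mathrm{REnd}(B_k)$ are quasi-isomorphisms. Thus $B_k$ is a two-sided tilting complex. The stacking maps are defined over $\mathcal O$ and are quasi-isomorphisms by (E3) and (N). This gives the braid relations.

Finally, concatenation gives a natural map $B_k(-,Y)\cdot X\to B_k(-,YX)$. It is onto by Lemma 1, since a minimal diagram can begin by separating the strands going to $Y$ from those going to $X$. Both sides are $\mathcal O$-free. Their ranks agree because the flip commutes with $F_i$ and with $-\otimes v_\mu$. ∎

## 4. Cups

Fix $\mu$ and put $D=D_\mu=R^\mu(2\mu)$. A *$\mu$-pair* is a word $\mu\,\mathbf j\,\mu$ with $\mathbf j$ black of weight $2\mu$.

**Lemma 4.**

1. *$D$ is a graded matrix superalgebra over $\mathcal O$. Denote its row module by $L'$.*
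2. *On words ending in $i$, the $\mu^i$-th power of the last dot vanishes in $D$.*
3. *Let $e\in T^{(\mu,\mu)}$ be the sum of the identities of the $\mu$-pairs. Then $eTe=D$ and $eT(1-e)Te=0$.*

*Proof.* (1) The weight $-\mu$ of $V_\mu$ is extremal. By (E1), $\bar D$ has one indecomposable projective, given by a monomial in divided powers, and its endomorphism ring is $\mathbb F$. Thus $\bar D$ is a matrix algebra. Lift a primitive idempotent of degree zero to $\varepsilon\in D$ and put $L'=\varepsilon D$. The map $D\to\mathrm{End}_{\mathcal O}(L')^{\rm op}$ is an isomorphism by (N).

(2) The module $\bar L'$ is simple of lowest weight. By [CR, Proposition 5.20],
$$\mathrm{End}(\mathrm{Res}_i\bar L')=\mathbb F[x]/(x^{\mu^i}),\tag{3}$$
where $x$ is the last dot. The operator $\xi(l)=(-1)^{p(i)|l|}\,lx$ on $\mathrm{Res}_iL'$ commutes with $R(2\mu-\alpha_i)$. If $\xi^{\mu^i}\neq0$, divide it by the largest possible power of 2. The reduction is a nonzero element of (3), in a degree where (3) vanishes. This is a contradiction.

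(3) By Lemma 1, $D$ surjects onto $eTe$. The latter is nonzero and $\mathcal O$-free, so the map is an isomorphism by (1).

Let $\mathbf j'$ be nonempty. By Lemma 1, every map from a pair to $\mu\mathbf j\mu\mathbf j'$ can be written so that it ends by moving $\mathbf j'$ to the right. Every map back can be written so that it begins by moving $\mathbf j'$ to the left. Their composite contains the power of the last dot that vanishes by (2). ∎

Therefore $L'$ extends by zero to a $T^{(\mu,\mu)}$-module $L=L_\mu$. Its reduction is the module $\bar L_\mu$ of (E4).

**Lemma 5.**

1. *The module $L\cdot X$ vanishes on words that do not start with a $\mu$-pair. For a $\mu$-pair $A$, concatenation gives $L(A)\otimes T(Y,X)\cong(L\cdot X)(AY)$.*
2. *The assignment $P_X\mapsto L\cdot X$ extends to an exact functor $M\mapsto L\boxtimes M$, with $(L\boxtimes M)(AY)=L(A)\otimes M(Y)$. It commutes with $-\cdot X$, and with $\mathrm{Res}_X$ when $X$ does not involve the first two red letters.*
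3. *We have $\sigma_{k+2}(L\boxtimes M)\cong L\boxtimes\sigma_kM$, naturally in $M$.*

*Proof.* The form in (E1) is nondegenerate, so every module has a class in the tensor product. The class $\ell$ of $\bar L$ has weight zero and is killed by all $E_i$, so it is invariant. Hence both $\ell\otimes-$ and contraction with $\ell$ commute with $F_i$ and $-\otimes v_\nu$. For every word $A=\mu\mathbf j\mu$, we get
$$\mathrm{rk}\,(L\cdot X)(AY)=\langle[P_{AY}],\ell\otimes[P_X]\rangle=\mathrm{rk}\,L(A)\cdot\mathrm{rk}\,T(Y,X).$$
All these modules are $\mathcal O$-free. This proves the vanishing assertion. It also shows that $L\cdot X=0$ when $X$ starts with a black letter, so concatenation is well defined.

The module $(L\cdot X)(AY)$ is spanned by elements $l\otimes d$ with $d$ a diagram. Such an element is zero if $L\cdot X$ vanishes on a slice of $d$. Otherwise no black strand crosses either of the first two red strands, so $d$ is a concatenation, up to sign. The map in (1) is therefore onto, and it is bijective by ranks. Part (2) follows.

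For (3), put $N_X=\sigma_{k+2}(L\cdot X)$. By (E4) and (N), this is an $\mathcal O$-free module with the same ranks as $L\boxtimes B_k(-,X)$. It is spanned by elements $l\otimes d$, where $d$ now contains the red crossing.

If a slice of $d$ does not start with a $\mu$-pair, the element is zero. On one side of the red crossing this follows from the vanishing of $L\cdot X$, and on the other from that of $N_X$. The same holds for slices $AY$ with $Y$ starting with a black letter. So concatenation $L(A)\otimes B_k(Y,X)\to N_X(AY)$ is well defined and onto. By ranks it is an isomorphism of bimodules. ∎

The bimodule defining $\cup=L\boxtimes-$ is finitely generated projective over the source algebra. So $\cup$ has a left adjoint $\cap$, given by derived tensor product with the dual bimodule.

## 5. Proof of Theorem A

For $\boldsymbol\mu=(\mu_1,\dots,\mu_m)$, put $K_{\boldsymbol\mu}=L_{\mu_1}\boxtimes\cdots\boxtimes L_{\mu_m}$. Let $\mathcal D$ be a plat diagram of $\mathcal L$ with the blackboard framing. Let $b$ be its braid, $\boldsymbol\mu$ its cup colours and $\boldsymbol\mu'$ its cap colours. Define
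$$C_n(\mathcal D)=\sigma_b(K_{\boldsymbol\mu})\otimes_T^LK_{\boldsymbol\mu'}^\vee,\qquad K^\vee=\mathrm{Hom}_{\mathcal O}(K,\mathcal O),$$
with the overall shift that Webster assigns to $\mathcal D$. By (E4), its reduction is Webster's complex. Up to that shift, its $\mathcal O$-dual is $\mathrm{RHom}(\sigma_bK_{\boldsymbol\mu},K_{\boldsymbol\mu'})$.

A *Hilden braid* is one that carries the standard system of cups to itself up to isotopy. We use Birman's theorem [Bi] for links with labelled components. It says that two plats of the same unframed unoriented coloured link are related by the following moves and their inverses:

- multiplication of $b$ on either side by a Hilden braid;
- stabilization $b\mapsto\sigma_2\circ(1_2\sqcup b)$, where the two new strands take the colour of the first cap.

**Lemma 6.** *If a Hilden braid $h$ carries the cup colours $\boldsymbol\mu$ to $\boldsymbol\nu$, then $\sigma_hK_{\boldsymbol\mu}$ is a shift of $K_{\boldsymbol\nu}$.*

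*Proof.* This holds modulo 2 by (E4). By (N), a shift of $\sigma_hK_{\boldsymbol\mu}$ is an $\mathcal O$-free module with the same ranks as $K_{\boldsymbol\nu}$. In particular, it is supported on words $A_1\cdots A_m$ with each $A_r$ a $\nu_r$-pair.

A diagram all of whose slices have this form has no red–black crossings. So the quotient of $T$ by all other words is a quotient of the matrix superalgebra $D_{\nu_1}\otimes\cdots\otimes D_{\nu_m}$. Both modules have the rank of its row module, so both are shifts of it. ∎

**Lemma 7.** *Suppose $\boldsymbol\lambda$ starts with $\mu$. Then $G=\cap\,\sigma_2\,\cup$ is a shift of the identity of $D^-(T^{\boldsymbol\lambda})$.*

*Proof.* Every nonzero object of $T^{\boldsymbol\lambda}$ has the form $\mu X$, and every morphism has the form $1_\mu\otimes t$ with $t\in\tilde T$. Put $Q=\sigma_2(L\boxtimes P_\mu)$. For a module $N$, Lemmas 3 and 5 give
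$$\begin{aligned}\mathrm{RHom}(GP_{\mu X},N)&\cong\mathrm{RHom}(Q\cdot X,\ L\boxtimes N)\\&\cong\mathrm{RHom}(Q,\ L\boxtimes\mathrm{Res}_XN)\\&\cong\mathrm{RHom}(Q,\ L\boxtimes P_\mu)\otimes^L_{\mathcal O}N(\mu X),\end{aligned}$$
naturally in $X$ and $N$. The last step holds because, for weight reasons, only the part of $\mathrm{Res}_XN$ without black strands contributes.

Modulo 2, $G$ is the functor of a curl, hence a shift. So $\mathrm{RHom}(Q,L\boxtimes P_\mu)$ has one-dimensional reduction. By universal coefficients it is a shift of $\mathcal O$.

By Yoneda's lemma, $GP_{\mu X}$ is a fixed shift of $P_{\mu X}$, naturally in $X$. The complex of bimodules defining $G$ is therefore a shift of $T^{\boldsymbol\lambda}$. ∎

Since each $\sigma_h$ is an equivalence, Lemma 6 gives invariance up to shift under Hilden moves on both sides. For stabilization, Lemma 5(3) gives
$$\mathrm{RHom}(\sigma_2\sigma_{1_2\sqcup b}\cup K_{\boldsymbol\mu},\ \cup K_{\boldsymbol\mu'})\cong\mathrm{RHom}(G\sigma_bK_{\boldsymbol\mu},\ K_{\boldsymbol\mu'}),$$
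and Lemma 7 applies.

Thus two plat diagrams of the framed oriented link $\mathcal L$ give complexes that agree up to a shift. Their reductions agree without a shift, by (E4). If the reductions vanish, so do the complexes. Otherwise, comparing their top nonzero homology groups shows that the shift in bidegree is zero.

The remaining assertions of Theorem A follow from (E4) and universal coefficients. ∎

## 6. Rigidity of the odd Khovanov cube

Let $\mathcal D\subset S^2$ be a connected link diagram with a marked point and crossing set $E$. For a state $S\in(\mathbb Z/2)^E$, let $\Gamma_S$ be the graph whose vertices are the circles of the resolution and whose edges are the surgery arcs.

Orient the arcs as in [ORS], so that each 1-arc is obtained from the 0-arc by a quarter turn in a fixed direction. Let $a_e=a_e(S)\in\mathcal O^{\rm circles}$ be the head of $e$ minus its tail.

The odd Khovanov complex has vertex groups $\Lambda(\mathcal O^{\rm circles})$. A merge identifies two generators, and a split is $\omega\mapsto a_e\wedge\omega$. The edges are multiplied by signs that make the faces anticommute.

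This requirement says nothing about *ladybug faces*, where two linked arcs lie on one circle, because both composites vanish there. Oriented ladybugs come in two types, exchanged by reversing one arrow. One requires the product of the four signs to be $+1$ on one type and $-1$ on the other. Either choice gives odd Khovanov homology [ORS, Pu].

The next proposition shows that having saddles in both directions forces all of this, including the ladybug signs.

**Proposition 8.** *Suppose the Tait graphs of $\mathcal D$ are loopless and 2-connected. Suppose we are given graded $\mathcal O$-free supermodules $V_S$, homogeneous maps $s_e:V_S\to V_{S+e}$ for all $S$ and $e$, and a family $\mathcal Y$ of odd operators of degree $-2$ acting on every $V_S$. Assume:*

- *(a) The map $s_e$ is even if $S_e=0$ and odd if $S_e=1$. For $e\ne f$, the maps $s_e$ and $s_f$ supercommute.*
- *(b) The members of $\mathcal Y$ anticommute, square to zero, and supercommute with every $s_e$.*
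- *(c) Modulo 2, $V_S$ is a shift of $(\mathbb F[x]/x^2)^{\otimes\rm circles}$ with $\deg x=-2$, and $s_e$ is Khovanov's saddle map. The members of $\mathcal Y$ reduce to sums of dots and span all such sums. One member $x_0$ reduces to the dot at the marked point.*

*Then the cube of even maps $s_e$, with the usual cube signs, is isomorphic to the odd Khovanov complex over $\mathcal O$, up to shift.*

*Proof.* **Step 1: exterior algebras.** Let $1_S$ generate the top degree of $V_S$. Choose members of $\mathcal Y$ reducing to a basis of the dots, and let $H_S$ be their span. By Nakayama's lemma and ranks, $V_S$ is free on $1_S$ over $\Lambda(H_S)$.

An operator of degree $-2$ anticommuting with $H_S$ is determined by its value on $1_S$, so it belongs to $H_S$. Thus $H_S$ contains $\mathcal Y$ and every $z_e:=s_e^2$. In particular $z_e^2=0$.

Let $m:V_S\to V_{S'}$ be a merge at $e$, and let $t$ be the reverse split. By (c), $m$ is onto and $t$ is injective. Since $tmtm=0$, we get $mt=0$. So $z_e=0$ whenever $e$ is a loop.

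The merge induces a surjection $H_S\to H_{S'}$ taking each member of $\mathcal Y$, and each $z_f$, to the operator of the same name. Its kernel is $\mathcal Oz_e$, by ranks and (c).

**Step 2: cycles.** Let $e_0,\dots,e_r$ be a cycle of $\Gamma_S$. Merging along $e_1,\dots,e_r$ makes $e_0$ a loop. Hence $z_{e_0}$ lies in the span of $z_{e_1},\dots,z_{e_r}$. By (c), $x_0$ and the $z_e$ for $e$ in a spanning tree form a basis of $H_S$.

The checkerboard colouring makes each arc black or white, and surgery on an arc changes its colour. A circle separates the black arcs touching it from the white ones, so every cycle is monochromatic. Consequently
$$H_S=\mathcal Ox_0\oplus H_S^b\oplus H_S^w,$$
where the last two summands are spanned by the black and the white $z_e$.

**Step 3: coordinates.** This step adapts the unique representability of graphic matroids. In the all-black state, $\Gamma_S$ is a Tait graph whose faces are the black regions of $\mathcal D$. By Step 2 and (c), each face $F$ gives a relation
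$$\sum_{e\in\partial F}u_{F,e}\,z_e=0$$
with unit coefficients.

The module of all relations has rank one less than the number of faces. So the face relations satisfy a linear dependence that is nonzero modulo 2. Modulo 2 it must be the sum over all faces, so its coefficients are units. Rescale the face relations so that their sum is zero. Each edge lies on two faces, so
$$u_{F,e}=[F:e]/c_e^b,$$
where $[F:e]=\pm1$ is the incidence number and the $c_e^b$ are units. We may multiply all the $c_e^b$ by a common unit.

Define $c_e^w$ in the same way from the all-white state. In any state, put $y_e=z_e/c_e^b$ or $y_e=z_e/c_e^w$, according to the colour of $e$.

In any state, the circles and arcs cut $S^2$ into discs corresponding to the regions $F$ of $\mathcal D$. Put $\rho_F=\sum[F:e]\,y_e$, summing over the arcs on the boundary of that disc. These arcs all have the colour of $F$. We claim that $\rho_F=0$.

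Suppose $F$ is black. Start from the all-black state and turn arcs white one at a time. A merge carries $\rho_F$ to $\rho_F$. After a split at $e$, the reverse merge shows that $\rho_F\in\mathcal Oz_e\subset H^w$. But $\rho_F\in H^b$, so it is zero. White regions are treated in the same way.

The boundaries of the discs generate the cycles of $\Gamma_S$. So there is an isomorphism $\mathcal O^{\rm circles}\to H_S$ taking the marked circle to $x_0$ and $a_e$ to $y_e$. These isomorphisms commute with merges, and we use them as identifications.

**Step 4: $c_e^w/c_e^b$ is independent of $e$.** Any two edges $e,f$ of the Tait graph lie on a common cycle. Merging along its other edges gives a state $J$ in which $e$ and $f$ are black and join the same two distinct circles. In $W=J+e+f$ they are white and again join the same two distinct circles.

Put $r=J_e$ and $r'=J_f$. Two parallel arrows, given the same quarter turn, point in opposite directions between the two new circles. Thus
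$$\frac{a_e(W)}{a_f(W)}=(-1)^{r+r'+1}\,\frac{a_e(J)}{a_f(J)}.\tag{4}$$

There are units $\alpha,\beta$ with $s_e1_W=\alpha\,s_f1_J$ and $s_f1_W=\beta\,s_e1_J$. Supercommutation applied to $1_J$ gives
$$z_e1_W=(-1)^{rr'}(\alpha/\beta)\,z_f1_W.$$
Applied to $1_W$, it gives
$$z_e1_J=(-1)^{(r+1)(r'+1)}(\alpha/\beta)\,z_f1_J.$$
So the ratios $z_e/z_f$ also satisfy (4). This says that $c_e^w/c_f^w=c_e^b/c_f^b$.

Rescale the white constants so that $c_e^w=c_e^b$ for all $e$. Then rescale the odd maps $s_e$ so that
$$z_e=a_e\quad\text{in every state.}$$

**Step 5: edges and faces.** Identify $\Lambda(H_S)$ with $V_S$ by $\omega\mapsto(-1)^{|\omega||1_S|}\,\omega1_S$. By (b), an even merge becomes a unit times the merge of [ORS].

An even split sends $1_S$ to a unit times $z_e1_{S'}$, so $|1_{S'}|=|1_S|+1$. By (b), it becomes a unit times $\omega\mapsto a_e\wedge\omega$.

Thus our complex consists of the maps of [ORS] multiplied by a 1-cochain $\theta$ on the cube, with values in $\mathcal O^\times$. On a face that is not a ladybug, the composites are nonzero. There $d^2=0$ forces the coboundary $\delta\theta$ to have the value required in [ORS].

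Now take a ladybug face with source $P$, middle vertices $A=P+e$ and $B=P+f$, and target $Q$. Changing the generators $1_S$ does not change $\delta\theta$, so we may arrange that
$$1_P=s_f1_B,\qquad 1_Q=s_e1_B=s_f1_A.$$
Then $|1_A|=|1_B|$, and
$$s_f1_P=a_f1_B,\qquad s_e1_P=s_fs_e1_B=z_f1_A=\frac{a_f(A)}{a_e(A)}\,a_e1_A.$$
Including the cube signs, $\delta\theta=-a_f(A)/a_e(A)$ on this face. This sign is symmetric in $e$ and $f$ by (4). It depends only on the oriented configuration, and it changes when one arrow is reversed. So it is $+1$ on one ladybug type and $-1$ on the other.

Therefore $\theta$ has the same coboundary as an edge assignment of [ORS]. The cube is contractible, so rescaling the vertex groups identifies the two complexes. ∎

## 7. Proof of Theorem B

Let $n=1$ and let all red labels be $\omega_1$. We need one more result from the even theory. It is in [We2, §4], where the action of cobordisms is credited to Chatav.

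**(E5)** Over $\mathbb F$, the cup and cap functors are biadjoint up to shift and define an action of Bar-Natan's cobordism 2-category. Crossings act by cones of saddles. On closed diagrams one obtains Khovanov's TQFT for $\mathrm{Ext}^*(\bar L,\bar L)=\mathbb F[x]/x^2$, where $x$ has homological degree 2 and internal degree $-2$.

**Lifting the saddles.** Let $T$ now denote the algebra with $2m$ red and $m$ black strands, and $T'$ the corresponding algebra for $m-1$. Here $L$ has rank one, so Lemma 5 gives a surjection $T\to T'$. Write it as a map of $T$-bimodules $u_1:T\to U_1$. Tensoring with $U_1$ is the functor $\cup\cap$.

Smoothing the red crossing does not change evaluations, so it defines a map $B_1\to T$. The sequence
$$0\to B_1\to T\xrightarrow{u_1}U_1\to0\tag{5}$$
is exact, for the following reasons. The composite is zero because a slice next to the red crossing does not start with a pair. The first map is injective modulo 2 by (2). The ranks add up because $\cup\cap$ acts as $1-\text{flip}$ on the Grothendieck group. Now apply (N).

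By Lemma 6, $\sigma_1L$ is a shift of $L$. Applying (5) to $L$ shows that it is $L[1]\{2\}$ up to parity, where braces denote the internal shift. By Lemma 3, $\sigma_1\cup$ is the same shift of $\cup$.

Composing (5) with $\sigma_1^{-1}$ therefore presents $\sigma_1^{-1}$, up to shift, as the cone of a map
$$v_1:U_1\to T[2]\{2\}.$$
Its reduction is nonzero. Otherwise $\bar\sigma_1^{-1}$ would take the simple module $\bar K$ to a decomposable object.

Conjugating by braids gives $U_k,u_k,v_k$ for every $k$. By (E4), $\bar U_k$ is the functor of the corresponding flat tangle.

The maps $\bar u_k$ and $\bar v_k$ are the saddles. Indeed, by adjunction both morphism spaces are shifts of $\mathrm{Ext}^*(\bar\cup,\bar\cup)$. Its part of homological degree zero is the centre of $\bar T'$. By (2), this embeds in the centre of a cyclotomic nilHecke algebra, which is the cohomology of a Grassmannian. So each saddle is the only nonzero map of its bidegree.

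The class $v_ku_k\in\mathrm{Ext}^2(T,T)$ has internal degree $-2$. By (1), applied to the bar resolution, it is **odd**. The same holds for the generator $x_0$ of $\mathrm{Ext}^2(L,L)\cong\mathcal O$.

**The cube.** Choose a plat with $m\ge2$. Insert cancelling pairs of crossings so that every odd-indexed generator occurs, and so that the braid word begins and ends with $\prod_{k\ \rm even}\sigma_k\sigma_k^{-1}$. One Tait graph then has a spanning subgraph consisting of $m$ vertical paths joined along the top and the bottom. So it is loopless and 2-connected, and so is its dual.

At each crossing $e$, write $\sigma_k^{\pm1}$ as a shifted cone of $u_k$ or $v_k$. Shift the terms so that this map $U_e^0\to U_e^1$ is even and of bidegree zero. The other saddle $U_e^1\to U_e^0$ is then odd. Put
$$V_S=H\Big(K\otimes^L\bigotimes_e^LU_e^{S_e}\otimes^LK^\vee\Big).$$
By (E5), the homology modulo 2 lies in homological degrees of a single parity. So $V_S$ is $\mathcal O$-free and reduces to Khovanov's vertex group.

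The saddles give maps $s_e$. They have even homological degree, so the super interchange law gives hypothesis (a) of Proposition 8.

Let $\mathcal Y$ consist of $x_0$, acting on the last cup of $K$, and of all the classes $v_ku_k$ inserted between consecutive tensor factors. They supercommute with one another and with the $s_e$. At different heights this is the interchange law. At equal heights it is the Eckmann–Hilton argument for the identity bimodule.

In particular $2(v_ku_k)^2=0$, so $(v_ku_k)^2$ vanishes on the free module $V_S$. Also $x_0^2\in\mathrm{Ext}^4(L,L)=0$. This gives (b).

Modulo 2, $v_ku_k$ is the sum of the dots on two adjacent strands. Together with $x_0$, these sums span all dots. This gives (c).

Finally, filter $C_1(\mathcal D)$ by the cube degree $|S|$. By Proposition 8, the first page of the spectral sequence is the odd Khovanov complex. The sum of the homological and internal degrees is constant on each $V_S$. In the total complex it equals $|S|$ plus a constant independent of $S$, because the edge maps are nonzero of bidegree zero.

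So there are no higher differentials and no extension problems. The overall shift is fixed by reduction modulo 2. ∎

## 8. Proof of Theorem C

Let $\mu=4\omega_n$, and let $T$ be the part of $T^{(\mu,\mu)}$ of black weight $2\mu$. Up to shift, the homology of the unknot is $\mathrm{Tor}^T_*(L,L^\vee)$, and its top group is $\mathrm{Tor}_0=\mathcal O$. We compute $\mathrm{Tor}_2$.

Take $e$ as in Lemma 4, and put $I=T(1-e)T$. Then $T/I=D$ and $eIe=0$. The surjections $eT\to D$ and $Te\to D$ give
$$\mathrm{Tor}_2^T(D,D)=eI\otimes_TIe.$$

Let $f$ be the sum of the identities of the words $\mu\mathbf j\mu i$. By Lemma 1, $eI$ is generated by $eTf$, and $Ie$ is generated by $fTe$. The kernel of the surjection $eTf\otimes_{fTf}fT\to eI$ is killed by $f$, so its tensor product with $Ie$ vanishes. Hence
$$\mathrm{Tor}_2^T(D,D)=eTf\otimes_{fTf}fTe.$$

By Lemma 4(2), every word that is nonzero in $D$ ends in $n$. Moving the last black strand across the second red strand identifies both $eTf$ and $fTe$ with $D$. These maps are onto by Lemma 1, and bijective by the ranks in (E1).

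By Lemma 1 again, $fTf$ is spanned by diagrams passing through a $\mu$-pair and diagrams without red–black crossings. The former act as zero on both modules, since $eIe=0$. The latter act through the super tensor product
$$R'=R(2\mu-\alpha_n)\otimes\mathcal O[x].$$
The identifications with $D$ respect this action, because the red–black crossings evaluate to $1$ and $x^4$, which are central in $R'$. Thus
$$\mathrm{Tor}_2^T(L,L^\vee)=L'\otimes_{R'}L'^{\vee}.$$
Its rank equals the rank of the algebra of all linear operators on $L'$ commuting with $R'$.

By (3), the operators commuting with $R(2\mu-\alpha_n)$ have basis $1,\xi,\xi^2,\xi^3$, where $\xi(l)=(-1)^{|l|}\,lx$. The operator $\xi$ anticommutes with right multiplication by $x$. So $\xi^r$ commutes with it exactly when $r$ is even or $x^{r+1}=0$. This leaves $r=0,2,3$, and the rank is 3.

For Webster's algebra over any field, the same computation applies without signs. All four powers of $x$ then commute with $R'$, and the dimension is 4. ∎
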